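# Kato's local ε-conjecture without the p-adic Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakamura constructed Kato's local ε-isomorphisms in rank two and proved their interpolation property using the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$ and Emerton's local–global compatibility. We give a short local proof that uses no representation theory of $\mathrm{GL}_2$. The isomorphism is defined by a limit formula, and the interpolation property is reduced to Lubin–Tate characters by Brauer induction. The proof works in every rank and for every $p$.

## 1. Introduction

Let $G=\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$, and let $\zeta=(\zeta_{p^n})$ be a basis of $\mathbf Z_p(1)$. A *coefficient ring* $R$ is either a finite extension of $\mathbf Q_p$ or a commutative complete noetherian semilocal $\mathbf Z_p$-algebra with finite residue fields. For an $R$-representation $T$ of $G$ of rank $d$, put $\alpha=\det T(\mathrm{rec}\,p)$ and
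$$H(T)=\big(\mathrm{Det}_R\,R\Gamma(G,T)\big)^{-1},\qquad Z(T)=\det T\otimes_R\{r\in W(\overline{\mathbf F}_p)\hat\otimes R:\varphi r=\alpha r\}.$$
Both are graded lines of degree $d$. Kato's fundamental line is $H(T)^{-1}\otimes Z(T)$.

**Theorem.** *For every $p$ there is a unique family of trivializations $\varepsilon_\zeta(T)$ of the fundamental lines, indexed by all $(R,T,\zeta)$, such that:*

- *(a) it is compatible with isomorphisms and base change;*
- *(b) it is multiplicative in exact sequences;*
- *(c) $\varepsilon_{\zeta^a}(T)=\det T(\mathrm{rec}\,a)\,\varepsilon_\zeta(T)$ for $a\in\mathbf Z_p^\times$;*
- *(d) $\varepsilon_{\zeta^{-1}}(T)$ and $\varepsilon_\zeta(T^*)$ pair to $\zeta^{\otimes d}\in R(d)$ under Tate duality, where $T^*=T^\vee(1)$;*
- *(e) for every de Rham representation $V$, $\varepsilon_\zeta(V)$ is the de Rham trivialization $\varepsilon_\zeta^{\rm dR}(V)$.*

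This is Kato's local ε-conjecture for commutative coefficients [K2, FK].

**Previous results.** Rank one is due to Kato [K2, Ve]. Twists of crystalline representations were treated in [BB, LVZ]. Nakamura [N1] extended the rank one theorem to the Robba ring and deduced the trianguline case.

The main theorem of [N2] (Theorem 1.1, made precise in Theorem 3.1 of the 2015 version) gives (a)–(d) for almost all families of rank at most two. It gives (e) in the trianguline case and, in a critical range of weights, in the non-trianguline case. Rodrigues Jacinto [RJ] completed rank two. These proofs use Colmez's correspondence [Co2], its locally algebraic vectors and Kirillov models, the classical local Langlands correspondence, and Emerton's global theorem [Em]. A construction in higher rank, with (e) for crystabelline representations, is announced in [N2, §2.3]. Ishida and Nakamura [IN] reduced the conjecture for cyclotomic deformations to modules whose weights are all zero.

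**What is new.** We prove the main theorem of [N2] without any of the representation-theoretic or global inputs just listed. We also remove its restrictions on the family, the weights and the rank. In §7 we check that our isomorphism is the one defined there. The global application in [N2], to Kato's Euler system, is not treated here.

Like [N2], we quote the rank one theorem, the Iwasawa theory of $(\varphi,\Gamma)$-modules and the density of crystalline points. Density is not needed for (a), (b) or (e).

**The argument.** Let $e_1,\dots,e_d$ be a basis of the $(\varphi,\Gamma)$-module whose wedge lies in $Z(T)$. Then $\varepsilon(T)$ is the value at the trivial character of
$$\lim_{n\to\infty}\ \alpha^{-n}\bigwedge_{i=1}^d(1+X)^{-1}\varphi^n(e_i).\tag{1}$$
The ratio $c=\varepsilon/\varepsilon^{\rm dR}$ depends only on the Weil group representation (§4). It tends to $1$ under highly ramified twists (§5). Lubin–Tate theory then forces $c=1$ on induced characters (§6), and Brauer induction finishes the proof.

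Several ideas are borrowed. The idea that the determinant governs $\varepsilon$ near the boundary of weight space is the Nakamura–Yasuda conjecture [N2, §2.3]. Lemma 1 refines the usual analysis of $D^{\psi=0}$ [Co1, KPX]. The de Rham side of Lemma 3 follows [IN]. Combining highly ramified twists with Brauer induction goes back to Deligne [De]. The curve of §6 was used in [MSVW] for ε-isomorphisms of analytic cohomology.

## 2. Conventions and quoted results

We fix $\zeta$ and omit it from the notation. The field $L\subset\mathbf C_p$ is finite over $\mathbf Q_p$ and is enlarged when necessary. Reciprocity maps send uniformizers to geometric Frobenius elements. The cyclotomic character $\chi:\Gamma\cong\mathbf Z_p^\times$ has weight $1$, and $\chi(\sigma_a)=a$. Put $t=\log(1+X)$ and $L_n=L\otimes\mathbf Q_p(\zeta_{p^n})$.

The letter $D$ denotes a $(\varphi,\Gamma)$-module of rank $d$. It is either the étale module $D(T)$ or a module over the Robba ring $\mathcal R_L$. The line $Z(D)\subset\det D$ consists of the eigenvectors of $\varphi$ and $\Gamma$ for the character of $\det D$. We choose a basis $z$ of it, so $\varphi z=\alpha z$. A trivialization is an isomorphism $Z(D)\to H(D)$, and we identify it with the image of $z$.

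Write $\Gamma=\Delta\times\gamma^{\mathbf Z_p}$ with $\Delta$ finite and $\gamma=\sigma_{1+2p}$. Put $Y=\gamma-1$ and $\nabla=\log\gamma/\log\chi(\gamma)$. Then $\Lambda=R[[\Gamma]]=R[\Delta][[Y]]$. The weight space $\mathcal W$ is a finite union of discs $|Y|<1$, and statements involving $Y$ are meant disc by disc. A character $\delta$ is the point at which $\sigma\in\Gamma$ has value $\delta(\sigma)^{-1}$.

**(A) De Rham modules** [Be]. Let $D$ be de Rham, with Weil–Deligne representation $W(D)$ and weights $h_j$. For $n\gg0$, localization at $\zeta_{p^n}-1$ gives a map $\iota_n$ to
$$D^+_{{\rm dif},n}=\bigoplus_j L_n[[t]]\,t^{h_j}f_j,$$
where $(f_j)$ is a basis of $D_{\rm dR}$ adapted to the filtration. One has $\iota_{n+1}\varphi=\iota_n$. Any other integers $h_j$ define a de Rham module inside $D[1/t]$ with the same $W(D)$. Up to enlarging $L$, de Rham modules of weight zero are equivalent to Weil–Deligne representations. Saturated submodules of $D$ correspond to subrepresentations of $W(D)$.

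**(B) The de Rham trivialization** [FK; N1, §3.3]. The trivialization $\varepsilon^{\rm dR}(D)$ is defined for all de Rham $D$ and satisfies (b), (c), (d). We need its formula only when $W(D)$ has no inertia invariants. Then $H^0=H^2=0$, and the sequence
$$0\to D_{\rm dR}/\mathrm{Fil}^0\xrightarrow{\exp}H^1(D)\xrightarrow{\exp^*}\mathrm{Fil}^0\to0$$
is exact. Call a basis $(x_j)$ of $H^1(D)$ *adapted* if $\exp^*x_j=f_j$ when $h_j\le0$ and $x_j=\exp f_j$ when $h_j>0$. For such a basis put
$$\theta(x_1\wedge\dots\wedge x_d)=\kappa_1^a\kappa_2^{d-a}f_1\wedge\dots\wedge f_d,\qquad a=\dim\mathrm{Fil}^0 .$$
Here $\kappa_1,\kappa_2$ are universal signs, fixed by the conventions for determinants and duality. We shall not need their values. Then
$$\theta(\varepsilon^{\rm dR}(D))=\prod_j\Gamma^*(h_j)\cdot\frac{z}{\varepsilon(W(D))\,t^{\sum h_j}}.\tag{2}$$
In this formula $\Gamma^*(h)=(h-1)!$ for $h>0$ and $\Gamma^*(h)=(-1)^h/(-h)!$ for $h\le0$. The factor $\varepsilon(W)$ is the local constant for the additive character $p^{-n}\mapsto\zeta_{p^n}$ and the measure giving $\mathbf Z_p$ volume $1$. The element $z$ is read as $\alpha^n\iota_n(z)$, or, for a representation $V$, as an element of $B_{\rm dR}\otimes\det V$.

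**(C) Iwasawa cohomology** [CC; Co1, VI.1; KPX, Thm. 3.1.1, Prop. 4.3.8, §4.4; Po]. The complex $C_\psi(D)=[D\xrightarrow{\psi-1}D]$, in degrees $1,2$, is perfect over $\Lambda$ in the étale case and over $\mathcal O(\mathcal W)$ in the Robba case. The two versions are compatible, and the derived fibre at $\delta$ is $R\Gamma(D(\delta))$. Put
$$H^{\rm Iw}(D)=(\mathrm{Det}\,C_\psi(D))^{-1}.$$

The map $1-\varphi\psi$ identifies $C_\psi(D)[1]$ with $D^{\psi=0}$ *near the boundary*. For artinian $R$, this means after inverting $Y$. In the Robba case it means over some region $r\le|Y|<1$. There $D^{\psi=0}$ is a vector bundle. Its sections on a closed annulus are the sections of $D$ killed by $\psi$ on the corresponding annulus in $X$.

Call a Robba module *ψ-regular* if $D/(\psi-1)=D^*/(\psi-1)=0$. Then $D^{\psi=1}$ is locally free of rank $d$. For ψ-regular modules these statements also hold over affinoid coefficient rings, compatibly with specialization.

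The quotient $D/(\psi-1)$ is finite over the coefficient ring, with fibres $H^2(D(\delta))$. By Tate duality, $D$ is therefore ψ-regular if it is absolutely irreducible of rank at least two, or has rank one and $\alpha\notin p^{\mathbf Z}$. The boundary statement is proved in [KPX] for ψ-regular modules. It is explicit in rank one [N1, §4.1], and follows over $L$ in general by dévissage.

Finally, suppose $D$ is de Rham and $\bar x\in H^1(D)$ is the specialization of $x\in D^{\psi=1}$. Then for $n\gg0$ [CC; N1, §2.2],
$$\exp^*\bar x=\text{the coefficient of }t^0\text{ in }p^{-n}\,\mathrm{Tr}_{L_n/L}\,\iota_n(x).\tag{3}$$

**(D) Rank one** [K2; N1, §4]. If $D$ has rank one, then $(1+X)^{-1}z\in D^{\psi=0}$ comes from a basis of $H^{\rm Iw}(D)$. If $D$ is de Rham, this basis specializes at the trivial character to $\varepsilon^{\rm dR}(D)$.

**(E) Local constants** [De, §4, especially Lemme 4.16]. Local constants are inductive in degree zero. If $W,W'$ have the same dimension and determinant, then $\varepsilon(W\otimes\eta)=\varepsilon(W'\otimes\eta)$ for all sufficiently ramified characters $\eta$.

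**(F) Density** [BIP]. Every framed deformation ring of a residual representation of $G$ is reduced and $p$-torsion free. Its crystalline points are Zariski dense.

The facts needed from Lubin–Tate theory are stated in §6.

## 3. Construction

For $n\ge2$ put $\gamma_n=\sigma_{1-p^n}$, $\Gamma_n=\gamma_n^{\mathbf Z_p}$, $Y_n=\gamma_n-1$ and
$$b_n(y)=(1+X)^{-1}\varphi^n(y).$$
The decomposition $D=\bigoplus_{i\bmod p^n}(1+X)^i\varphi^n(D)$ gives
$$D^{\psi=0}=\bigoplus_{\sigma\in\Gamma/\Gamma_n}\sigma\, b_n(D),\qquad \gamma_n b_n(y)=b_n\big((1+X)\gamma_ny\big).\tag{4}$$

Let $B$ be one of the following rings:

- $R((X))$, with $R$ artinian;
- the ring of functions on a closed annulus or circle on which $D$ is defined;
- the ring of Laurent series over $\mathcal O_L$ converging on $\rho\le|X|<1$.

Let $M=\bigoplus Be_i$ be the corresponding module of sections of $D$.

**Lemma 1.** *For $n\gg0$, every $y\in M$ has a unique expression*
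$$b_n(y)=\sum_i a_{i,n}(Y_n)\,b_n(e_i),\qquad a_{i,n}\in B.$$
*Moreover $\sum_i a_{i,n}e_i\to y$ as $n\to\infty$.*

*Proof.* Give $B$ the norm $|\sum a_jX^j|=\max|a_j|\rho^j$, and give $M$ the maximum norm. For artinian $R$, use the trivial norm on $R$ and any $\rho<1$. For an annulus, use both boundary radii.

Since $\gamma_n(X)/X\to1$ and $\gamma_ne_i\to e_i$, the operator norm of $\gamma_n-1$ on $M$ tends to $0$. By (4), the action of $Y_n$ on $b_n(M)$ corresponds to the operator
$$X_n=X+(1+X)(\gamma_n-1)$$
on $M$. Multiplication by $X$ scales all norms by $\rho$. Hence $X_n$ is invertible for large $n$, and $\|X_n^j-X^j\|\le\epsilon_n\rho^j$ for all $j\in\mathbf Z$, with $\epsilon_n\to0$.

Thus $\sum a_ie_i\mapsto\sum a_i(X_n)e_i$ is well defined and within $\epsilon_n$ of the identity. It is bijective for large $n$, and its inverse tends to the identity. ∎

By (4), the $b_n(e_i)$ form a basis of the $\psi=0$ module over the corresponding ring of functions on $\mathcal W$. For any $y_1,\dots,y_d\in M$, taking determinants gives
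$$\bigwedge b_n(y_i)=g_n(Y_n)\bigwedge b_n(e_i),\qquad g_n\longrightarrow\frac{y_1\wedge\dots\wedge y_d}{e_1\wedge\dots\wedge e_d}\ \text{ in }B.\tag{5}$$

Now choose a basis of $D$ with $e_1\wedge\dots\wedge e_d=z$, and put
$$\omega_n=\alpha^{-n}\,b_n(e_1)\wedge\dots\wedge b_n(e_d).$$
Since $b_{n+1}=b_n\varphi$, formula (5) gives
$$\omega_{n+1}=g_n(Y_n)\,\omega_n,\qquad g_n\to1.\tag{6}$$
Another basis with the same wedge changes $\omega_n$ by a factor of the same kind.

By (C), $\omega_n$ is a basis of $H^{\rm Iw}(D)$ near the boundary. We extend it inwards by discarding a polar factor. This factor will turn out to tend to $1$.

**Integral coefficients.** Let $R$ be artinian. Every unit of $R[\Delta]((Y))$ is uniquely a product
$$g^+\cdot Y^a(1+h),$$
where $g^+\in\Lambda^\times$, the integer $a$ is locally constant, and $h\in Y^{-1}R[\Delta][Y^{-1}]$ is nilpotent. Hence $\omega_n=P_n\omega_n^+$ uniquely, with $P_n=Y^a(1+h)$ and $\omega_n^+$ a basis of $H^{\rm Iw}(D)$.

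In (6), $g_n(Y_n)$ eventually lies in $\Lambda^\times$ and tends to $1$. So $P_n$ is eventually constant, and $\omega_n^+$ converges to a basis $\varepsilon^{\rm Iw}(T)$. For complete $R$, pass to the limit over its artinian quotients.

**Robba modules.** Put $\rho_m=|\zeta_{p^m}-1|$. Fix $m\ge2$ such that $D$ and its basis are defined on $\rho_m\le|X|<1$. For $n\gg0$, $\omega_n$ trivializes $H^{\rm Iw}(D)$ on
$$A_n=\{\rho_m\le|Y_n|\le\rho_{m+1}\}=\{r_n\le|Y|\le r_{n+1}\},\qquad r_{n+1}=r_n^{1/p}.$$

A unit on a closed annulus or circle factors uniquely as $g^+\cdot Y^a(1+h)$. Here $g^+$ is a unit on the closed disc bounded by the outer circle, and $h$ has only negative powers of $Y$ and satisfies $|h|<1$. If the unit is within $\epsilon<1$ of $1$, then so are both factors.

We obtain $\omega_n=P_n\omega_n^+$ as before. Apply (6) on the circle $A_n\cap A_{n+1}$. It shows that $\omega_n^+$ converges to a basis $\varepsilon^{\rm Iw}(D)$ of $H^{\rm Iw}(D)$, with
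$$\sup_{|Y|\le r_{n+1}}\big|\omega_n^+/\varepsilon^{\rm Iw}(D)-1\big|\longrightarrow0.\tag{7}$$
It also shows that $P_n$ converges, for the Gauss norm $|\cdot|_1$, to a series
$$P_D=Y^a(1+h),\qquad h\in Y^{-1}\mathfrak m_L[[Y^{-1}]].$$

**Definition.** In both cases, $\varepsilon(D)$ is the value of $\varepsilon^{\rm Iw}(D)$ at the trivial character.

By (5), the construction is independent of the basis and linear in $z$. Using a wider annulus shows that it is independent of $m$. It commutes with base change. For an exact sequence, choose a basis adapted to the submodule. Then $\omega_n$ is multiplicative, and hence so are $\varepsilon$ and $P$.

In rank one, $\omega_n=(1+X)^{-1}z$. So (D) gives $P_D=1$, and $\varepsilon(D)=\varepsilon^{\rm dR}(D)$ when $D$ is de Rham.

Twisting by a character $\delta$ of $\Gamma$ translates $\omega_n$ on $\mathcal W$, by the substitution $1+Y\mapsto\delta(\gamma)^{-1}(1+Y)$. Therefore $P_{D(\delta)}$ is a constant multiple of the translate of $P_D$. If $P_D=1$, then $\varepsilon(D(\delta))$ is the value of $\varepsilon^{\rm Iw}(D)$ at $\delta$.

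**Lemma 2.** *For a lattice $T$ in an $L$-representation $V$, the integral construction agrees with the construction for $D_{\rm rig}(V)$.*

*Proof.* By [CC], $D(T)$ has an overconvergent basis $(e_i)$, and the elements of $D(T)^{\psi=1}$ are overconvergent. Choose $\Lambda$-independent $x_1,\dots,x_d\in D(T)^{\psi=1}$. Take $B$ of the third kind, with $\rho=\rho_m$ so close to $1$ that $M$ contains the $x_i$ and is stable under $\Gamma$ and $\psi$.

The ring $B$ maps to every $(\mathcal O_L/p^k)((X))$. Also, $B[1/p]$ is dense in the functions on every closed subannulus of $\rho_m\le|X|<1$. So Lemma 1 for $B$ shows that, for large $n$, $\omega_n$ is a basis in the integral theory and on the whole region $r_n\le|Y|<1$.

It also shows that $(x_1\wedge\dots\wedge x_d)/\omega_n$ is the same Laurent series in both theories. The same then holds for $\omega_n/b$, where $b$ is a basis of $H^{\rm Iw}(D(T))$. The analytic factorization of this unit has integral factors, and it reduces modulo $p^k$ to the artinian factorization. Thus $\omega_n^+$ and $P_n$ agree in the two theories. ∎

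In particular, $\varepsilon(V)$ is independent of the lattice. This proves (a) and (b).

## 4. The discrepancy depends only on the Weil representation

For de Rham $D$ put
$$c(D)=\varepsilon(D)/\varepsilon^{\rm dR}(D)\in L^\times.$$
It is multiplicative in exact sequences and equals $1$ in rank one. This already proves (e) for trianguline representations.

Call $D$ *simple* if $W(D)$ is absolutely irreducible and ramified and, when $d=1$, also $\alpha\notin p^{\mathbf Z}$. Simple modules are ψ-regular, and (2) applies to them.

**Lemma 3.** *For simple $D$, both $c(D)$ and $P_D$ depend only on $W(D)$.*

*Proof.* By (A), it suffices to compare $D$ with the submodule $D'$ obtained by replacing $h=h_1$ by $h+1$. Take $z'=tz$, so that $\alpha'=p\alpha$.

We have $D/D'=\varinjlim_m\prod_{n\ge m}L_nt^hf_1$, on which $\psi$ acts through $p^{-1}\mathrm{Tr}_{L_{n+1}/L_n}$. By ψ-regularity and the normal basis theorem,
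$$D^{\psi=1}/D'^{\,\psi=1}\cong\varprojlim L_nt^h\cong\mathcal O(\mathcal W)/(h-\nabla).$$
Hence $H^{\rm Iw}(D')=(h-\nabla)H^{\rm Iw}(D)$.

Applying (5) to a basis of $D'$ gives $\omega_n'=p^{-n}g_n(Y_n)\omega_n$ with $g_n\to t$. On the other hand,
$$p^n(h-\nabla)=p^nh-\frac{p^n}{\log(1-p^n)}\log(1+Y_n)=\tilde g_n(Y_n),\qquad \tilde g_n\to t.$$
The Gauss norm on a circle is multiplicative. So the unit $\omega'_n/((h-\nabla)\omega_n)$ tends to $1$ on the circles $|Y|=r_n$. Therefore
$$P_{D'}=P_D,\qquad\varepsilon^{\rm Iw}(D')=(h-\nabla)\,\varepsilon^{\rm Iw}(D).\tag{8}$$

*Case $h\ne0$.* The map $H^1(D')\to H^1(D)$ is an isomorphism compatible with $\theta$. By (8), $\varepsilon(D')=h\,\varepsilon(D)$. By (2) and $\Gamma^*(h+1)=h\Gamma^*(h)$, the same relation holds for $\varepsilon^{\rm dR}$.

*Case $h=0$.* Choose $x_1\in D^{\psi=1}$ with $\exp^*\bar x_1=f_1$. We claim that $\nabla x_1\in D'^{\,\psi=1}$ specializes to $\exp_{D'}f_1$.

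Let $\gamma_0$ generate $\Gamma$. If $p=2$, let it generate $\Gamma/\Delta$ and project everything to the $\Delta$-invariants. Put $\ell=\frac{p-1}p\log\chi(\gamma_0)$. In the $(\psi,\gamma_0)$-complex, $x$ specializes to the class of $(\ell x,0)$. Also, $\exp_{D'}f$ is the class of
$$((\gamma_0-1)y,(\psi-1)y)$$
for any $y\in D'[1/t]$ with $\iota_ny\equiv f\bmod D'^+_{{\rm dif},n}$ for all $n\gg0$ [N1, §2.2].

Take $y=\ell\frac{\nabla}{\gamma_0-1}x_1$. On $D^+_{{\rm dif},n}/D'^+_{{\rm dif},n}=L_nf_1$, the operator $\ell\frac\nabla{\gamma_0-1}$ is $p^{-n}\mathrm{Tr}_{L_n/L}$. So $\iota_ny\equiv f_1$ by (3). The resulting cocycle is $(\ell\nabla x_1,0)$, which proves the claim.

Choose $x_2,\dots,x_d\in D'^{\,\psi=1}$ so that $\nabla x_1,x_2,\dots,x_d$ specialize to an adapted basis of $H^1(D')$. Then $x_1,\dots,x_d$ specialize to an adapted basis of $H^1(D)$. Since $\Gamma^*(0)=\Gamma^*(1)$, formulas (2) and (8) give
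$$c(D')/c(D)=-\kappa_2/\kappa_1 .$$
This sign does not depend on $D$. Taking $D$ simple of rank one shows that it is $1$. ∎

**Lemma 4.** *Let $N$ be simple, of weight zero and rank at least two. Let $N_u$ be $N$ with Frobenius $u\varphi$. Then $P_{N_u}=P_N$, and $c(N_u)=c(N)u^k$ for an integer $k$ independent of $u$.*

*Proof.* Let $u$ vary in a closed annulus $U\subset\mathbf G_m$. The family is ψ-regular because its fibres are. So $H^{\rm Iw}$ is a line bundle on $\mathcal W\times U$. The module $N_u^{\psi=0}$, the elements $\omega_n$ and the factors in (6) do not depend on $u$. For large $n$, $\omega_n$ trivializes $H^{\rm Iw}$ on $A_n\times U$.

Use $\omega_n$ to glue $H^{\rm Iw}$ on $|Y|\le r_{n+1}$ to the trivial bundle on $\{|Y|\ge r_n\}\cup\{\infty\}$. This gives a line bundle on $\mathbf P^1_U$ trivialized along $\infty$, which is therefore $\mathcal O(a)$ for some $a$. Equivalently, the factorization $\omega_n=P_n\omega_n^+$ exists over $\mathcal O(U)$.

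The convergence in §3 is uniform in $u$. Hence $\varepsilon(N_u)$ and the coefficients of $P_{N_u}$ are analytic on $\mathbf G_m$. These coefficients are bounded by $1$, so they are constant.

By (2) and (3), $\varepsilon^{\rm dR}(N_u)$ is also analytic in $u$. Indeed, the twist replaces $\iota_n$ by $u^{-n}\iota_n$ and multiplies $\varepsilon(W)$ by a fixed power of $u$. Thus $c(N_u)$ is an invertible analytic function on $\mathbf G_m$, and so is a monomial. ∎

**Proposition 5.** *There is a homomorphism $W\mapsto c(W)$ on the Grothendieck group of smooth $\overline{\mathbf Q}_p$-representations of the Weil group such that $c(D)=c(W(D))$. It satisfies*
$$c(W\otimes\mathrm{unr}(u))=c(W)u^{k(W)}$$
*for some integer $k(W)$. Moreover, $P_D=1$ for every de Rham $D$.*

*Proof.* Filter $D$ so that the graded pieces have absolutely irreducible $W$. The assertions about $c$ then follow from Lemmas 3 and 4 and the rank one case.

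For the last assertion, we may assume that $D$ is simple of rank at least two. Let $\delta=\chi^{|\Delta|}$. Then $W(D(\delta))$ is an unramified twist of $W(D)$, so $P_{D(\delta)}=P_D$. Hence $P_D$ is an eigenvector for the substitution $1+Y\mapsto\delta(\gamma)^{-1}(1+Y)$.

Expand $P_D$ in descending powers of $1+Y$. Since $\delta(\gamma)$ has infinite order, we get $P_D=(1+Y)^a$. But $P_D\equiv Y^a\bmod\mathfrak m_L$, so $a=0$. ∎

## 5. Highly ramified twists

We regard a finite order character $\eta$ of $\Gamma$ as a character of $\mathbf Q_p^\times$ with $\eta(p)=1$.

**Proposition 6.** *For every $W$, we have $c(W\otimes\eta)\to1$ as the conductor of $\eta$ tends to infinity.*

*Proof.* We may assume $W=W(N)$ with $N$ simple of weight zero. Take $m$ as in §3 and put $l=m+1$. Let $\eta$ have conductor $p^{n+l}$ with $n\ge l$ large. Then $\eta$ lies on the circle $|Y|=r_{n+1}$.

We have $|P_n-1|_{r_n}<1$, and $|P_n-1|_1\to0$ by Proposition 5. Comparing coefficients gives
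$$|P_n-1|_{r_{n+1}}\le|P_n-1|_1^{1-1/p}\longrightarrow0.$$
Together with (7), this gives $\omega_n(\eta)/\varepsilon(N(\eta))\to1$. It remains to show that
$$\omega_n(\eta)=\varepsilon^{\rm dR}(N(\eta))\qquad\text{for } n\gg0.\tag{9}$$

By (3), the dual exponential of the specialization at $\eta$ of $x\in N^{\psi=1}$ is
$$\lambda(x)=p^{-n-l}\sum_{s\in(\mathbf Z/p^{n+l})^\times}\eta(s)\,\sigma_s(\iota_{n+l}x)\bmod t,$$
where we omit the basis of $L(\eta)$. Now $\iota_{n+l}\varphi x=\iota_{n+l-1}x$ has coefficients in $L_{n+l-1}$, so $\lambda(\varphi x)=0$. Thus $\lambda(x)=\lambda((1-\varphi)x)$.

The map $\lambda$ is continuous and equivariant on the sections of $N^{\psi=0}$ over $A_n$. It therefore factors through the fibre at $\eta$, where it computes $\exp^*$.

Modulo $t$ we have $\iota_{n+l}b_n(e_i)=\zeta_{p^{n+l}}^{-1}\iota_l(e_i)$. Define $s_0\in(\mathbf Z/p^l)^\times$ by $\eta(1+p^ny)=\zeta_{p^l}^{s_0y}$. Summing over the cosets of $1+p^n\mathbf Z_p$ kills all terms with $s\not\equiv s_0\bmod p^l$. Hence, after mapping $L_{n+l}$ to $\mathbf C_p$,
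$$\lambda(b_n(e_i))=g_\eta\,\sigma_{s_0}(\iota_le_i),\qquad g_\eta=p^{-n-l}\sum_s\eta(s)\zeta_{p^{n+l}}^{-s}.$$
Taking the wedge product gives
$$\theta(\omega_n(\eta))=\kappa_1^d\,\alpha^{-n}g_\eta^d\,\sigma_{s_0}(\iota_lz).$$

This depends on $N$ only through its rank and determinant. By (2) and (E), so does $\theta(\varepsilon^{\rm dR}(N(\eta)))$ for large $n$. So it suffices to check (9) for $\det N\oplus\mathcal R_L^{d-1}$, where it follows from (D). ∎

## 6. Induced characters

Let $K/\mathbf Q_p$ have degree $d$, uniformizer $\pi$ and residue field of order $q$.

**Proposition 7.** *For every ramified smooth character $w$ of $K^\times$, we have $c(\mathrm{Ind}_K^{\mathbf Q_p}w)=1$.*

For a finite order character $\eta$ of $\mathcal O_K^\times$ and $s\in\overline{\mathbf Q}_p^\times$, write
$$c(\eta,s)=c(\mathrm{Ind}\,w),\qquad\text{where } w|_{\mathcal O_K^\times}=\eta^{-1},\ w(\pi)=s.$$
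By Proposition 5, this is a monomial in $s$. We shall interpolate it analytically in $\eta$.

### Facts from Lubin–Tate theory

Fix a Lubin–Tate group for $\pi$. Let $\chi_\pi:G_K\to\mathcal O_K^\times$ be its character, $\partial$ its invariant derivation, $t_\pi\in tB_{\rm dR}^{+\times}$ its period, and $(\varpi_n)$ a generator of its Tate module. Put $K_n=K(\varpi_n)$.

**(L1)** (Tate; [Se, Ch. III, Appendix].) Let $\tau\in G\setminus G_K$, and let $L$ contain the conjugates of $K$. Then $g\mapsto\chi_\pi(\tau^{-1}g\tau)$ is a coboundary on $G_L$ with values in $\mathbf C_p^\times$.

**(L2)** (Kato [K1, Ch. II, Thm. 2.1.7]; see also [SV].) Let $\mathbf u$ be a norm-compatible system of principal units of the fields $K_n$, with Coleman series $\mathrm{Col}_{\mathbf u}$. For $k,n\ge1$, its twisted Kummer class in $H^1(K_n,K(\chi\chi_\pi^{-k}))$ has dual exponential
$$\pm\frac{\pi^{-nk}}{(k-1)!}\,(\partial^k\log\mathrm{Col}_{\mathbf u})(\varpi_n)\cdot t_\pi^k\,t^{-1}.$$
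The sign is independent of $n$ and $\mathbf u$.

**(L3)** (Schneider–Teitelbaum [ST].) Over $\mathbf C_p$, the Lubin–Tate open disc is isomorphic, as an $\mathcal O_K$-module, to the variety of locally $K$-analytic characters of $\mathcal O_K$. Write $a\mapsto\langle a,y\rangle$ for the character attached to $y$. Then $\partial_y\langle a,y\rangle=\Omega a\langle a,y\rangle$ for a constant $\Omega\ne0$. Every analytic function on the disc is $y\mapsto\int\langle a,y\rangle\,d\mu(a)$ for a unique $K$-analytic distribution $\mu$.

In particular, $\langle a,\varpi_n\rangle=\mathbf e(a/\pi^n)$ for one additive character $\mathbf e$ of $K$, which is trivial on $\mathcal O_K$ but not on $\pi^{-1}\mathcal O_K$.

Let $\mathfrak X$ be the smooth rigid curve of locally $K$-analytic characters of $\mathcal O_K^\times$. Let $x\in\mathfrak X$ be the inclusion character. A character trivial on the roots of unity of $K$ is the composite of $\log$ with an analytic character of a fixed lattice $\pi^{-r}\mathcal O_K$. By (L3), such characters form a connected set. So the components of $\mathfrak X_{\mathbf C_p}$ are indexed by the characters of the roots of unity of $K$.

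Consequently the points $x^k$, $k\ge1$, meet every component. They lie in an affinoid, and each is an accumulation point:
$$x^{k+(q-1)p^i}\longrightarrow x^k\qquad(i\to\infty).\tag{10}$$

### Proof of Proposition 7

**Step 1: an analytic family.** For $\delta\in\mathfrak X$, put
$$V_\delta=\mathrm{Ind}_{G_K}^G\big(\chi\cdot(\delta\circ\chi_\pi)^{-1}\big).$$
Let $v_1,\dots,v_d$ be the basis given by coset representatives $\tau_1=1,\tau_2,\dots,\tau_d$. The family is defined over $\mathcal O_K[[\mathcal O_K^\times]]$. Choose $z$ over that ring. Then $z=r(\delta)\,v_1\wedge\dots\wedge v_d$, with $r$ invertible and analytic on $\mathfrak X_{\mathbf C_p}$.

Let $\mathfrak X^\circ$ be the complement of the points, at most two, where $H^0$ or $H^2$ is nonzero. On $\mathfrak X^\circ$ the spaces $H^1(V_\delta)$ form a vector bundle of rank $d$. By (a), $\varepsilon(V_\delta)$ is an analytic basis of its determinant.

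We construct $d$ sections of this bundle. The first is the Kummer class $\mathbf u_\delta$ of a system $\mathbf u$ as in (L2).

For $j\ge2$, work on an affinoid $\mathrm{Sp}\,A\subset\mathfrak X^\circ_L$. There is $\mathrm{wt}\in A$ with $\delta(a)=\exp(\mathrm{wt}\cdot\log a)$ for $a$ near $1$. Taking logarithms in (L1) gives $y_j\in\mathbf C_p$ with
$$gy_j-y_j=\log\chi_\pi(\tau_j^{-1}g\tau_j)\qquad(g\in G_L).$$
By subtracting an algebraic number and enlarging $L$, we can make $y_j$ as small as we wish. Then $\xi_j=\exp(\mathrm{wt}\cdot y_j)$ is a unit of $\mathbf C_p\hat\otimes_LA$, and
$$\xi_jt^{-1}v_j\in(t^{-1}\mathbf C_p\hat\otimes_LV_A)^{G_L}=(t^{-1}\mathbf C_p\hat\otimes_{\mathbf Q_p}V_A)^G .$$
Tensor the exact sequence of Banach representations
$$0\to\mathbf Q_p\to t^{-1}(B^+_{\rm cris})^{\varphi=p}\to t^{-1}\mathbf C_p\to0$$
with $V_A$, and let $\exp$ be the connecting map. Put
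$$E_j=\xi_j^{-1}\otimes\exp(\xi_jt^{-1}v_j).$$
Since $(\mathbf C_p\hat\otimes_LA)^{G_L}=A$, the period $\xi_j$ is unique up to $A^\times$. So $E_j$ is independent of the choices and glues to a section over $\mathfrak X^\circ_{\mathbf C_p}$.

**Step 2: values at de Rham points.** Let $\delta=x^k\eta$, where $k\ge1$ and $\eta$ has finite order and conductor $\pi^n$ with $n\ge1$. Below, $A\sim B$ means that $A=C_kB$, where $C_k\ne0$ may depend on $k$ but **not on $\eta$, $n$ or $\mathbf u$**.

The representation $V_\delta$ is de Rham with weights $1-k,1,\dots,1$. Its Weil representation is $\mathrm{Ind}\,w$, where
$$w|_{\mathcal O_K^\times}=\eta^{-1},\qquad w(\pi)=s_k:=\pi^k/q .$$
It has no inertia invariants, so $\delta\in\mathfrak X^\circ$ and (2) applies. We compute in $D_{\rm dR}(V_\delta)=(B_{\rm dR}\otimes_LV_\delta)^{G_L}$.

Let $\mu$ be the distribution attached by (L3) to $\log\mathrm{Col}_{\mathbf u}$. The function $\mu(\delta)=\int_{\mathcal O_K^\times}\delta\,d\mu$ is analytic on $\mathfrak X_{\mathbf C_p}$. Put
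$$\mathfrak g(\eta)=\sum_{a\in(\mathcal O_K/\pi^n)^\times}\eta(a)^{-1}\mathbf e(a/\pi^n).$$
By (L3) and the usual identity for primitive Gauss sums,
$$\sum_a\eta(a)^{-1}(\partial^k\log\mathrm{Col}_{\mathbf u})([a]\varpi_n)=\Omega^k\,\mathfrak g(\eta)\,\mu(\delta).$$
The dual exponential carries corestriction to trace, so (L2) gives
$$\exp^*\mathbf u_\delta\sim\pi^{-nk}\,\mathfrak g(\eta)\,\mu(\delta)\,t^{k-1}v_1\pmod{t^kB_{\rm dR}^+v_1}.\tag{11}$$

For $j\ge2$, $\xi_j(\delta)E_j(\delta)$ is the Bloch–Kato exponential of a vector of $D_{\rm dR}\cap B_{\rm dR}v_j$ with leading term $\xi_j(\delta)t^{-1}v_j$. Compare leading terms in (2). The periods $\xi_j$ cancel, and we obtain
$$\frac{\mathbf u_\delta\wedge E_2\wedge\dots\wedge E_d}{\varepsilon^{\rm dR}(V_\delta)}\sim r(\delta)^{-1}\,\pi^{-nk}\,\mathfrak g(\eta)\,\varepsilon(\mathrm{Ind}\,w)\,\mu(\delta).\tag{12}$$

The additive character of $\mathbf Q_p$, composed with $\mathrm{Tr}_{K/\mathbf Q_p}$, is $a\mapsto\mathbf e(b\pi^ea)$ for fixed $b\in\mathcal O_K^\times$ and $e\in\mathbf Z$. Inductivity in degree zero and Tate's formula give
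$$\varepsilon(\mathrm{Ind}\,w)\sim\eta(b)^{-1}\,s_k^{\,n}\,\mathfrak g(\eta^{-1}).$$
Now $s_k^n=\pi^{nk}q^{-n}$ and $\mathfrak g(\eta)\mathfrak g(\eta^{-1})=\eta(-1)q^n$. So every factor in (12) that involves the conductor cancels. The right side becomes $\sim r(\delta)^{-1}\delta(-b)^{-1}\mu(\delta)$.

Define an analytic function on $\mathfrak X^\circ_{\mathbf C_p}$ by
$$F(\delta)=r(\delta)\,\delta(-b)\,\frac{\mathbf u_\delta\wedge E_2\wedge\dots\wedge E_d}{\varepsilon(V_\delta)} .$$
We have proved that
$$c(\eta,s_k)\,F(x^k\eta)=C_k\,\mu(x^k\eta)\qquad(k\ge1,\ \eta\ne1).\tag{13}$$

**Step 3: choice of $\mathbf u$.** For $\delta\ne1$, the classes $\mathbf u_\delta$ span $H^1(V_\delta)$. Indeed, consider the Iwasawa cohomology of $\mathbf Z_p(1)$ along the tower $(K_n)$. Both $H^2$ and the quotient of $H^1$ by the units are $\mathbf Z_p$ with trivial action, so they vanish after localizing at $\delta$.

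At a point $x^k\eta$ as in Step 2, $\exp^*$ is nonzero. By (11), some $\mathbf u$ therefore has $\mu(x^k\eta)\ne0$. Choose one such point in each component. Since $\mu$ is additive in $\mathbf u$, a single $\mathbf u$ works at all of these finitely many points. Fix it.

Now $\mu$ has finitely many zeros in each affinoid. By (13), the meromorphic function $\Phi=\mu/F$ satisfies, for each $\eta\ne1$,
$$\Phi(x^k\eta)=c(\eta,s_k)/C_k\qquad\text{for all but finitely many }k\ge1.\tag{14}$$

**Step 4: rigidity.** Let $\eta_1,\eta_2\ne1$ have finite order, and put
$$\Psi(\delta)=\Phi(\delta\eta_1)/\Phi(\delta\eta_2).$$
Write $c(\eta_1,s)/c(\eta_2,s)=\beta s^j$. By (14), $\Psi$ is regular at $x^k$ with value $\beta s_k^j$ for almost all $k$. Since $s_k\to0$, continuity along the sequence (10) forces $j=0$. The points $x^k$ accumulate in every component, so $\Psi$ is identically $\beta$.

Evaluate $\Psi$ at $x^k\nu$, where $\nu$ has finite order and $\nu\eta_1,\nu\eta_2\ne1$. By (14),
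$$c(\nu\eta_1,s)/c(\nu\eta_2,s)=\beta\tag{15}$$
for infinitely many $s$. Both terms are monomials, so (15) holds for all $s$.

Let $\eta'$ be a highly ramified character of $\Gamma$, and put $\nu=(\eta'\circ N_{K/\mathbf Q_p})^{-1}$ on $\mathcal O_K^\times$. Twisting $\mathrm{Ind}\,w$ by $\eta'$ replaces $(\eta_i,s)$ by $(\nu\eta_i,\,s\,\eta'(N\pi))$. So Proposition 6 and (15) give $\beta=1$.

Thus $c(\eta,s)=c_0s^{j_0}$ is independent of $\eta\ne1$. Proposition 6 now gives
$$c_0\big(s\,\eta'(N\pi)\big)^{j_0}\longrightarrow1\qquad\text{for every }s.$$
Taking absolute values gives $j_0=0$, and then $c_0=1$. ∎

## 7. End of the proof

**Proof of (e).** By Proposition 5 and the rank one case, it suffices to show that $c(W)=1$ for irreducible $W$ of dimension at least two. By Proposition 7, it suffices to write $W$ as an integer combination of representations induced from *ramified* characters.

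This property is invariant under unramified twists. So we may assume that $W$ is a faithful representation of a finite Galois group $\bar G$. Its inertia subgroup is nontrivial and solvable. It therefore contains a nontrivial abelian subgroup $A$ that is normal in $\bar G$.

By Clifford theory, $W=\mathrm{Ind}_{G'}^{\bar G}W'$, where $A$ acts on $W'$ by a character $\lambda\ne1$ and $G'$ is the stabilizer of $\lambda$. By Brauer's theorem,
$$W'=\sum_i n_i\,\mathrm{Ind}_{H_i}^{G'}w_i$$
for characters $w_i$. Take $\lambda$-isotypic parts. The restriction of $\mathrm{Ind}_{H_i}^{H_iA}w_i$ to $A$ is multiplicity free. So each term becomes either zero or the induction of a character of $H_iA$ extending $\lambda$. Such a character is ramified. This proves (e).

**Proof of (c), (d) and uniqueness.** By (a), it suffices to treat the universal representation over a framed deformation ring. Each assertion says that a certain unit of that ring equals $1$. By (e) and (B), this holds at every crystalline point. By (F), it holds identically. The theorem is proved. ∎

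The same argument applies to the coefficients of the integral polar factor $\lim P_n$. This factor equals $1$ at crystalline points, by Lemma 2 and Proposition 5. So it always equals $1$, and $\varepsilon^{\rm Iw}(T)=\lim\omega_n$. This is formula (1).

**Comparison with Nakamura's definition.** The isomorphism in [N2] is defined through Colmez's convolution. This is the $\Gamma$-linear map $\mathcal C:\det(D^{\psi=0})\to(\det D)^{\psi=0}$ given by
$$\mathcal C(x_1\wedge\dots\wedge x_d)=\lim_N\sum_{i_1,\dots,i_d\in(\mathbf Z/p^N)^\times}(1+X)^{i_1\cdots i_d}\,\varphi^N\Big(\bigwedge_k\sigma_{j_k}y_k\Big),$$
where $j_k=\prod_{k'\ne k}i_{k'}$ and $y_k=\psi^N((1+X)^{-i_k}x_k)$. We claim that
$$\mathcal C(\varepsilon^{\rm Iw}(T))=\sigma_{-1}^{\,d-1}\,\varepsilon^{\rm Iw}(\det T).\tag{16}$$

We may assume that $R$ is artinian. Take $x_k=b_n(e_k)$. The sum at level $N=n$ has a single term, with all $i_k=-1$. It equals $\alpha^n\sigma_{-1}^{d-1}((1+X)^{-1}z)$.

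Passing from level $N\ge n$ to level $N+1$ replaces each $\bigwedge_k\sigma_{j_k}y_k$ by
$$\sum_{0\le a_1,\dots,a_d<p}(1+X)^{\sum j_ka_k+O(p^N)}\,\varphi\Big(\bigwedge_k\sigma_{j_k+O(p^N)}\,\psi\big((1+X)^{-a_k}y_k\big)\Big).$$
Without the terms $O(p^N)$, this is exactly $\bigwedge_k\sigma_{j_k}y_k$.

The elements $y_k$ have the form $\psi^{N-n}((1+X)^ae_k)$, so they stay in a fixed bounded subset of $D$. By the estimate $\|\gamma_N-1\|\to0$ from Lemma 1, the errors lie in $X^{m(N)}R[[X]]z$ with $m(N)\to\infty$. These submodules are stable under $\varphi$ for large $N$. Summing over $N\ge n$ and letting $n\to\infty$ proves (16).

Thus $\mathcal C$ is an isomorphism, and it descends to an isomorphism $H^{\rm Iw}(D)\cong H^{\rm Iw}(\det D)$. These are parts (1) and (2) of [N2, Thm. 3.1]. The element $\sigma_{-1}$ has value $1$ at the trivial character, so our $\varepsilon(T)$ is the isomorphism of part (3) there. Finally, $\mathcal C$ is defined on $D[1/p]$. Hence $\varepsilon(T)[1/p]$ is independent of the lattice, which also covers the coefficient rings $R[1/p]$ allowed in [N2].
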